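\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newcommand{\sC}{\mathscr C}
\newcommand{\sG}{\mathscr G}
\newcommand{\sM}{\mathscr M}
\newcommand{\sO}{\mathscr O}
\newcommand{\CC}{\mathbb C}
\newcommand{\fm}{\mathfrak m}
\newcommand{\wl}{\omega^{\log}}
\newcommand{\Spec}{\operatorname{Spec}}

\title[Stable reduction for meromorphic connections]{Stable reduction and compact moduli for meromorphic connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Simpson compactified the moduli space of connections on a fixed curve by letting the constant $\hbar$ in the Leibniz rule tend to zero. His limits forget what happens at turning points, and a similar loss occurs when poles collide.

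We let $\hbar$ be a section of a line bundle on a nodal twisted curve, and introduce a stability condition that forbids turning points. We prove a stable reduction theorem for meromorphic connections in every rank and genus, and use it to compactify their moduli space, with the curve and the poles both varying. The compactification contains degenerations of the curve, confluences of poles and WKB limits. Every rescaled limit of a one-parameter family either has constant coefficients or occurs on a component of the stable limit.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The moduli space of connections on a smooth projective curve was constructed in \cite{Si1} and compactified in \cite{Si2}. Logarithmic poles were added in \cite{Ni}, and irregular poles in \cite{InS}. A family of linear differential equations can leave these spaces in three ways: the curve may degenerate, the poles may collide, or the coefficients may blow up. The problem treated here is to find the analogue, for differential equations, of the space of stable maps. We want a separated and compact moduli space in which all three may happen together, and in which the equations that appear after rescaling are kept as part of the limit.

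We first recall what the known compactification loses. An $\hbar$-connection, for $\hbar\in\CC$, satisfies $\nabla(fe)=f\nabla e+\hbar\,e\otimes df$. The boundary in \cite{Si2} consists of non-nilpotent Higgs bundles, the case $\hbar=0$, up to scaling. Consider
\begin{equation}\label{eq:schr}
t^2y''=Q(z,t)\,y,\qquad Q(z,t)=t^{2m/(m+2)}P\big(t^{-2/(m+2)}z\big),
\end{equation}
where $P$ is a monic polynomial of degree $m\geq1$. As $t\to0$, the limit is a Higgs field with eigenvalues $\pm z^{m/2}dz$. It is nilpotent at the turning point $z=0$ and does not depend on $P$. But in the coordinate $u=t^{-2/(m+2)}z$ the equation reads $y''=P(u)y$, and this is the equation that connects the WKB solutions across the turning point.

Colliding poles present the same difficulty. If the poles are treated as markings, they never meet, and the classical confluences are absent. If they are allowed to meet freely, the limit can be a pole whose leading coefficient is nilpotent or zero, and again a rescaled equation has been lost.

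Several parts of the problem have been studied. Simpson's compactification is extended to logarithmic connections on smooth curves in \cite{dCH}. Higgs bundles on nodal curves are treated in \cite{BBN,DH}, and moduli spaces for the unfolding of a generic irregular singularity are built in \cite{In}. These constructions do not record the rescaled equations. For a single family, the rescalings at a turning point go back to Iwano and Sibuya \cite{IwS}. In non-archimedean language they are governed by the radius of convergence, which is known to be controlled by a finite graph \cite{Ba,PP}. For connections that are also flat in the direction of the parameter, turning points can be removed by blowing up \cite{Sa,An,Ke2,Mo}. We know of no moduli space, in any rank $n\geq2$, whose boundary carries this information.

In this paper we construct one. We take $\hbar$ to be a homomorphism
\[
\hbar:\wl_\sC\longrightarrow M
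\]
of line bundles on a nodal twisted curve. Its isolated zeros are poles of the equation, and the components on which it vanishes identically are the WKB regions. Our stability condition asks that the leading coefficient be non-nilpotent at each zero of $\hbar$, other than the simple zeros at non-special points. We show that this condition is open, that it selects a unique limit curve for every family, and that the resulting stack has a separated good moduli space in which the closure of the locus of smooth curves is proper.

Our positivity condition, and the plan of first blowing up with logarithmic differentials and then contracting tails and bridges, are those used in \cite{CGLLZ} for sections of line bundles twisted by powers of $\wl$. The theorems of \cite{CGLLZ} do not apply here, because the coefficients of a connection are not sections of such bundles. We replace vanishing orders by the spectral norm of a differential module, computed as in the Christol--Dwork theorem (see \cite{Ke1}). The link between that norm and nilpotence, Proposition~\ref{prop:criterion}, is a counterpart for connections of the fact that a singular vector field is log canonical exactly when its linear part is not nilpotent \cite{MP}.

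There are two limits to what we prove. We do not characterize the stable objects that can be smoothed. Also, a turning point in our sense is a point where \emph{all} eigenvalues of the leading coefficient vanish. For trace-free systems of rank two, such as \eqref{eq:schr}, this is the classical notion. In higher rank, a coincidence of only some eigenvalues does not produce a new component.

\section{An outline of the construction}\label{sec:outline}

We work over $\CC$. Twisted curves are connected, proper and balanced, as in \cite{AV}. A special point is a node or a marking, and $\wl=\omega_\sC(\Sigma)$. We write $\pi$ for the map to the coarse curve. Local computations take place on \'etale charts. Fix a rank $n\geq1$ and put $N=n!$.

\begin{defi}
An \emph{anchored curve} is a tuple $(\sC,\Sigma,M,\hbar)$, where $(\sC,\Sigma)$ is a pointed twisted curve, $M$ is a line bundle on whose fibers the stabilizers act faithfully, and $\hbar:\wl\to M$ is a homomorphism. A \emph{module} on it is a coherent sheaf $E$ with a $\CC$-linear map $\nabla:E\to E\otimes M$ such that
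\[
\nabla(fe)=f\nabla e+e\otimes\hbar(df).
\]
A \emph{prestable connection} $\xi=(\sC,\Sigma,M,\hbar,E,\nabla)$ is an anchored curve with a torsion-free module that has rank $n$ on every component.
\end{defi}

In a family, $E$ is flat and $\nabla$ is linear over the base. Given a local generator $m$ of $M$, we write
\[
\nabla e=De\otimes m,\qquad \hbar(df)=\delta(f)\,m .
\]
Thus $\delta$ is a vector field and $D(fe)=fDe+\delta(f)e$. Pull $E$ back to the normalization of $\sC$ and divide by torsion. The result is a vector bundle of rank $n$ on which $D$ acts. If $\hbar(p)=0$, then $D$ induces a linear endomorphism of its fiber on each branch at $p$. We call this endomorphism the \emph{leading term} on that branch.

\begin{defi}
A point $p$ is \emph{irregular} if $\hbar(p)=0$ and $p$ is not a simple zero of $\hbar$ at a non-special point. An irregular point is a \emph{turning point} if the leading term on some branch at $p$ is nilpotent.
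\end{defi}

In particular, every point of a component with $\hbar\equiv0$ is irregular. Put
\[
H=M^{\otimes 3N}\otimes\wl,\qquad \sG=\bigoplus_{j=0}^{N-1}M^{\otimes j}.
\]
For a coherent sheaf $F$, with $B$ running over the components of $\sC$, put
\[
\chi_M(F)=\chi(F\otimes\sG^\vee),\qquad r(F)=\sum_B\operatorname{rk}_B(F)\deg(H|_B),
\]
\[
\psi(F)=r(E)\chi_M(F)-\chi_M(E)r(F).
\]

\begin{defi}\label{def:stable}
A prestable connection is \emph{$\hbar$-stable} if
\begin{itemize}
\item[\textbf{S-1}.] it has no turning points;
\item[\textbf{S-2}.] $H$ has positive degree on every component;
\item[\textbf{S-3}.] $\psi(F)\leq0$ for every submodule $F\subset E$.
\end{itemize}
\end{defi}

Condition S-3 is slope semistability of the module. Semistable modules of a given slope form an abelian category of finite length, closed under extensions. Two $\hbar$-stable connections are \emph{S-equivalent} if an isomorphism of their anchored curves identifies the direct sums of their Jordan--H\"older factors.

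Suppose that $\sC$ is an ordinary smooth curve and that $\hbar\neq0$ has divisor $\Delta$. Then $\nabla$ is a meromorphic connection with poles bounded by $\Sigma+\Delta$, and S-3 is the usual semistability. Condition S-1 says that the leading coefficient is not nilpotent wherever $\Sigma+\Delta$ has multiplicity at least two. It holds for all logarithmic connections and for generic irregular ones. Singularities of fractional slope are accommodated by orbifold markings.

Fix the genus $g$, the number $\ell$ of markings, $d=\deg M$ and $\chi=\chi_M(E)$. Let $\sM$ be the stack of $\hbar$-stable connections with these invariants. Our main results are the following.

\begin{theo}\label{thm:reduction}
Let $k\supset\CC$ be algebraically closed. After a finite base change, every $\hbar$-stable connection on a smooth curve over $k(\!(t)\!)$ extends to an $\hbar$-stable family over $k[\![t]\!]$. The extension of the anchored curve is unique, and the special fiber is unique up to S-equivalence.
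\end{theo}

\begin{theo}\label{thm:moduli}
The stack $\sM$ is algebraic and of finite type, with affine diagonal. It has a separated good moduli space $\mathbf M$, whose closed points are the S-equivalence classes. The connections on smooth curves form an open subspace of $\mathbf M$, and its closure is proper over $\CC$.
\end{theo}

The stable limit has at most $\deg H=3Nd+2g-2+\ell$ components. In Theorem~\ref{thm:noloss} we show that every other rescaling of the family produces an equation with constant coefficients.

\section{The $\hbar$-stability condition}\label{sec:stability}

\subsection{Splitting by eigenvalues}
Let $k\supset\CC$ be algebraically closed.

\begin{lemm}\label{lem:split}
Let $(A,\fm)$ be a complete noetherian local $k$-algebra with residue field $k$. Let $\delta$ be a $k$-derivation with $\delta(A)\subset\fm$ that is nilpotent on $\fm/\fm^2$. Let $P$ be a finite $A$-module with an additive operator $D$ satisfying $D(fe)=fDe+\delta(f)e$. Then $P=\bigoplus_{\lambda\in k}P_\lambda$, where $P_\lambda$ is a $D$-stable submodule on which $D-\lambda$ is topologically nilpotent. The functor $P\mapsto P_\lambda$ is exact.
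\end{lemm}

\begin{proof}
The derivation $\delta$ is nilpotent on each $A/\fm^j$, and $D$ acts $k$-linearly on the finite-dimensional space $P/\fm^jP$. By the formula
\[
(D-\lambda)^a(fe)=\sum_i\binom ai\delta^i(f)\,(D-\lambda)^{a-i}e,
\]
its generalized eigenspaces are $A$-submodules. By Nakayama's lemma, only eigenvalues on $P/\fm P$ occur. Now take the limit over $j$. Maps commuting with $D$ respect the decomposition, which gives exactness.
\end{proof}

We put $P'=\bigoplus_{\lambda\neq0}P_\lambda$. On this summand $D$ is bijective.

Let $\xi$ be a prestable connection over $k$, or a family of them over $k[\![t]\!]$, and let $p$ be an irregular point of the closed fiber. The lemma applies to $A=\widehat\sO_p$ and $P=\widehat E_p$. Indeed, if $p$ is special, then $\delta$ is an element of $\fm$ times a logarithmic vector field, so $\delta(\fm)\subset\fm^2$. Otherwise $\delta=h\partial_z$ with $h\in(z^2,t)$, which is again nilpotent on $\fm/\fm^2$.

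\begin{lemm}\label{lem:support}
In this situation, the multiplicity of $\lambda$ as an eigenvalue of the leading term on a branch is the rank of $P_\lambda$ along that branch. For a family over $k[\![t]\!]$, the following also hold.
\begin{enumerate}
\item If $p$ is not a turning point, the support of $P'$ is all of $\Spec A$.
\item If the generic fiber is smooth and $p$ is a turning point, then $P'=0$.
\end{enumerate}
\end{lemm}

\begin{proof}
The decomposition passes to the vector bundle on the normalization. The fiber of the summand coming from $P_\lambda$ is a quotient of $P_\lambda/\fm P_\lambda$, so its only eigenvalue is $\lambda$. This proves the first statement.

In a family, $P_\lambda$ has no $t$-torsion. At the generic point of a branch of the closed fiber, $A$ localizes to a discrete valuation ring with uniformizer $t$, so $P_\lambda$ is free there. Its rank along the branch is therefore its generic rank on the component of $\Spec A$ containing the branch. Every component contains a branch, and (1) follows. If the generic fiber is smooth, $A$ is a domain, so the ranks on all branches agree. In (2), the torsion-free sheaf $P'/tP'$ thus has rank zero on every branch. It vanishes, and so does $P'$.
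\end{proof}

The proof also shows that in a limit of smooth curves, the two leading terms at an irregular node have the same characteristic polynomial.

\begin{lemm}\label{lem:elementary}
Assume S-1. Then every stabilizer has order at most $n$. If a component $B$ has $\deg\wl|_B>0$, then $\deg M|_B\geq0$.
\end{lemm}

\begin{proof}
A stabilizer $\mu_a\neq1$ acts trivially on $\wl|_p$ and faithfully on $M|_p$. So $\hbar(p)=0$, and $p$ is irregular. The set of eigenvalues of a leading term is invariant under multiplication by $\mu_a$ and contains a nonzero element. Hence $a\leq n$.

If $\hbar|_B\neq0$, then $\deg M|_B\geq\deg\wl|_B$. Otherwise $\nabla$ is a non-nilpotent Higgs field on the normalization of $B$. Some coefficient of its characteristic polynomial is then a nonzero section of a positive power of $M$.
\end{proof}

So under S-1 and S-2, the bundles $M^{\otimes N}$ and $H$ descend to the coarse curve, and $H$ is ample there. Moreover $\sG$ contains every character of every stabilizer. By \cite{OS}, the map $\sG\otimes\pi^*\pi_*(F\otimes\sG^\vee)\to F$ is then surjective for every coherent $F$, and the quotients of a given sheaf with fixed $r$ and $\chi_M$ form a projective Quot scheme.

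\subsection{Openness}

The stack of prestable connections is algebraic and locally of finite type. This is known for twisted curves \cite{Ol} and for line bundles and coherent sheaves on them \cite{Li}. The choices of $\hbar$ and $\nabla$ form affine schemes over those stacks, since $\nabla$ is a splitting of an extension of $E$ by $E\otimes M$.

\begin{lemm}\label{lem:open}
The $\hbar$-stable connections form an open substack.
\end{lemm}

\begin{proof}
Condition S-1 is constructible, so it suffices to treat a family over $k[\![t]\!]$ whose closed fiber satisfies it. Let $q$ be an irregular point of the generic fiber. After a base change it defines a section, which meets the closed fiber at a point $p$. The irregular locus is closed, so $p$ is irregular. The operator $D$ is linear and surjective on the restriction of $P'$ to the section. By Lemma~\ref{lem:support}(1), $P'$ has positive rank on each branch at $q$. So each leading term at $q$ is bijective on a nonzero summand, and $q$ is not a turning point.

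Condition S-2 is clearly open. For S-3, the quotient modules form a closed subscheme of the Quot scheme, defined by the vanishing of the $\sO$-linear map $F\to(E/F)\otimes M$ induced by $\nabla$. Over a base of finite type, $\chi_M(E/F)$ is bounded below. So destabilizing quotients have finitely many invariants $(r,\chi_M)$, and they form a proper scheme over the base. Its image is the locus where S-3 fails.
\end{proof}

\begin{lemm}\label{lem:isom}
For two $\hbar$-stable families, the isomorphisms between their anchored curves form an affine scheme over the base. The diagonal of $\sM$ is affine.
\end{lemm}

\begin{proof}
Isomorphisms of the coarse curves together with the ample bundles $H$ form an affine scheme. As the stabilizers act faithfully on $M$, we recover $(\sC,M)$ from the coarse curve by
\begin{equation}\label{eq:seifert}
\sC=\Big[\Spec\Big(\bigoplus_{j\in\mathbb Z}\pi_*M^{\otimes j}\Big)\Big/\mathbb G_m\Big];
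\end{equation}
see \cite{AH}. This algebra is generated in degrees $|j|\leq N$. The rest of an isomorphism of anchored curves therefore consists of isomorphisms of finitely many flat coherent sheaves, subject to closed conditions. The same holds for $(E,\nabla)$.
\end{proof}

\section{Examples}

The following local computations illustrate the definition. They are not used in the proofs.

\subsection{Turning points}
In \eqref{eq:schr} we have $\delta=t\partial_z$, so $\hbar$ vanishes on the whole curve at $t=0$. In the stable limit, the turning point is replaced by a rational tail with coordinate $u$, on which $\hbar\neq0$ and the equation is $y''=P(u)y$. This equation has slope $(m+2)/2$ at the node $u=\infty$. So $M$ has degree $m/2$ on the tail, and the node has stabilizer $\mu_2$ when $m$ is odd. A simple turning point gives a tail carrying the Airy equation, and a double one gives the Weber equation.

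\subsection{Two colliding poles}
Take $D=z(z-t)\partial_z+A(z,t)$ with $A$ holomorphic, so that the generic fiber has simple poles at $0$ and $t$. The limit depends on $A$.
\begin{itemize}
\item If $A(0,0)$ is not nilpotent, no component is added. This is the classical confluence to a double pole.
\item If $A=zA_1+tA_2$ with $A_1,A_2$ constant, the residues stay bounded. The two poles move onto a tail with coordinate $z/t$, which carries a Fuchsian system with three singular points.
\item Let $A=\left(\begin{smallmatrix}0&z-bt\\1&0\end{smallmatrix}\right)$ with $b\neq0,1$. Both poles fall into a node with stabilizer $\mu_2$. On the original component the equation has slope $1/2$ at this node. On the other side is an Airy tail with coordinate $t^{-4/3}(z-bt)$.
\end{itemize}

\subsection{Comparison with twisted quasimaps}
Let $n=1$ and $E=\sO$. Then $\nabla=\hbar\circ d+a$, and $(a,\hbar)$ is a section of $M\oplus(M\otimes(\wl)^{-1})$. Conditions S-1 and S-2 are the $\Omega$-stability of \cite{CGLLZ} for $\mathbb P^1$, with $R$-charges $(0,-1)$ and parameter $A=1/3$.

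\section{Stable reduction}\label{sec:reduction}

In this section $R=k[\![t]\!]$ and $K=k(\!(t)\!)$, and $\overline K$ carries the $t$-adic absolute value. We replace $R$ by finite extensions without changing notation.

\subsection{The norm of a connection}

Let $F$ be the function field of an integral curve over $\overline K$. A \emph{vertex} $v$ of $F$ is an absolute value extending that of $\overline K$ whose residue field $k(v)=\sO_v/\fm_v$ is transcendental over $k$. These are the Berkovich points of type 2. They are given by the components of the closed fibers of nodal models, and they have the same value group as $\overline K$. An extension of a vertex to a finite extension of $F$ is again a vertex.

For a $\overline K$-derivation $\delta$ of $F$, put $|\delta|_v=\sup|\delta f|_v/|f|_v$. If $u\in\sO_v$ has nonconstant reduction, then
\begin{equation}\label{eq:normdelta}
|\delta|_v=|\delta u|_v .
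\end{equation}
Indeed, in characteristic zero $u$ is \'etale at the generic point of the component, so $\partial_u$ preserves $\sO_v$. For a one-form $\eta$, put $|\eta|_v=|\langle\eta,\delta\rangle|_v/|\delta|_v$ with any $\delta\neq0$. Then $|df|_v\leq|f|_v$.

Let $V$ be an $n$-dimensional $F$-vector space with an additive operator $D$ satisfying $D(fe)=fDe+\delta(f)e$. Assume that $\delta\neq0$ or that $D$ is not nilpotent. Define
\[
\|D\|_v=\inf\ \max(|\delta|_v,|A|_v).
\]
The infimum is over all bases of $V$, and $|A|_v$ is the largest absolute value of an entry of the matrix of $D$. Clearly $\|fD\|_v=|f|_v\|D\|_v$.

\begin{lemm}\label{lem:norm}
There are $a_1,\dots,a_n\in F$ such that, for every vertex $v$,
\begin{equation}\label{eq:norm}
\|D\|_v=\max\big(|\delta|_v,\ |a_1|_v,\ |a_2|_v^{1/2},\dots,|a_n|_v^{1/n}\big).
\end{equation}
The infimum is attained, and it is unchanged by finite extensions of $F$. Moreover, $\|D\|_v<1$ if and only if $|\delta|_v<1$ and $D^je\to0$ for all $e\in V$.
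\end{lemm}

\begin{proof}
For the supremum norm of any basis, $|De|\leq\max(|\delta|_v,|A|_v)\,|e|$. All these norms are equivalent. This gives the ``only if'' part of the last assertion.

If $\delta\neq0$, take a cyclic vector $e$ and write $D^ne+a_1D^{n-1}e+\dots+a_ne=0$. If $\delta=0$, let the $a_i$ be the coefficients of the characteristic polynomial. Choose $c\in\overline K$ whose absolute value is the right side of \eqref{eq:norm}. In some basis, $D/c$ has an integral matrix with characteristic polynomial $X^n+\sum a_ic^{-i}X^{n-i}$. For $\delta\neq0$, use the basis $(D/c)^ie$. For $\delta=0$, use a basis of $\sum_{i<n}(D/c)^i\Lambda$, where $\Lambda$ is any $\sO_v$-lattice. Hence $\|D\|_v\leq|c|$.

If $|\delta|_v=|c|$, equality is clear. If $|\delta|_v<|c|$, then $D/c$ acts on the reduction of the lattice as a non-nilpotent linear map. So $|(D/c)^je'|=1$ for some $e'$ and all $j$, and the first paragraph gives $\|D/c\|_v\geq1$. The same vector proves the ``if'' part: when $|\delta|_v<1\leq|c|$, the sequence $D^je'$ does not tend to zero. Invariance under extension follows from \eqref{eq:normdelta} and \eqref{eq:norm}.
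\end{proof}

We call a lattice \emph{optimal} if it is stable under $D/c$, where $|c|=\|D\|_v$. A basis attaining the infimum spans an optimal lattice.

\subsection{Detecting turning points}

Consider a prestable family over $R$ whose generic fiber satisfies S-1. Each vertex of a component of the geometric generic fiber has a center on the closed fiber. If the center is a closed point $p$, we extend the vertex to a chart at $p$, and we take $D$ and $\delta$ with respect to a generator of $M$ on that chart.

\begin{prop}\label{prop:criterion}
\leavevmode
\begin{enumerate}
\item If $p$ is not a turning point, then $\|D\|_v\geq1$ for every vertex $v$ centered at $p$.
\item If $p$ is a turning point and the generic fiber is smooth, then $\|D\|_v<1$ for some vertex $v$ centered at $p$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) If $\hbar(p)\neq0$, then $\delta$ pairs to a unit with a local generator $dz$ or $dz/z$ of $\wl$. That generator has norm at most one, so $|\delta|_v\geq1$. If $p$ is a non-special simple zero, then $\delta=h\partial_z$, and $\delta(h)/h=\partial_zh$ is a unit at $p$. Again $|\delta|_v\geq1$.

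Now let $p$ be irregular, and suppose $\|D\|_v<1$. Then $|\delta|_v<1$, and $D$ is contracting on the completion $V\otimes\widehat F_v$. The local homomorphism $\sO_p\to\sO_v$ extends to $A=\widehat\sO_p\to\widehat\sO_v$. By Lemma~\ref{lem:support}(1), $P'\otimes_A\widehat F_v$ is a nonzero summand of $V\otimes\widehat F_v$. The image of $P'\otimes_A\widehat\sO_v$ is a $D$-stable lattice in this summand. Its reduction is a nonzero quotient of $(P'/\fm P')\otimes_kk(v)$, so $D$ is bijective on it. This contradicts the contraction.

(2) We first choose $v$ with $|\delta|_v<1$. At a node $xy=t^e$, take $v$ such that $x/t^{e/2}$ has nonconstant reduction. At any other point, take $v$ such that $z/t^{1/2}$ has nonconstant reduction, where $z$ is a coordinate that defines the marking if there is one. By \eqref{eq:normdelta}, the vector field $\theta=x\partial_x-y\partial_y$, respectively $\theta=z\partial_z$, has norm one. If $p$ is special, $\delta=h\theta$ with $h\in\fm_p$. Otherwise $\delta=(h/z)\theta$ with $h\in(z^2,t)$. In both cases $|\delta|_v<1$.

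The lattice $\Lambda=\sO_v\cdot E_p$ is then $D$-stable, and its reduction is a quotient of $E|_p\otimes_kk(v)$. By Lemma~\ref{lem:support}(2), $D$ is nilpotent on $E|_p$. So $D^n$ has operator norm less than one for $\Lambda$, and Lemma~\ref{lem:norm} gives $\|D\|_v<1$.
\end{proof}

\subsection{Uniqueness of the anchored curve}

\begin{prop}\label{prop:unique}
Given two $\hbar$-stable families over any discrete valuation ring containing $\CC$, an isomorphism of their generic fibers extends to their anchored curves.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:isom} we may extend the ring, so we assume it is $R$. We show that the anchored curve is determined by the generic fiber, which need not be smooth.

For a vertex $v$ of a component of the geometric generic fiber, define a norm on rational sections of $H$ by
\[
|m^{\otimes3N}\otimes\eta|_v=\|\nabla/m\|_v^{-3N}\,|\eta|_v ,
\]
and extend it to the powers of $H$. It depends only on the generic fiber. Suppose that $v$ is given by a component of the closed fiber, and that $m$ and $\eta$ are generators there. Then $D=\nabla/m$ has an integral matrix and $|\delta|_v\leq1$. By S-1, either $|\delta|_v=1$ or the reduction of $D$ is not nilpotent. So $\|D\|_v=1$, and a generator of $H$ has norm one. If instead $v$ is centered at a closed point, a generator of $H$ there has norm at most one, by Proposition~\ref{prop:criterion}(1).

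The closed fiber is reduced. So a section of a line bundle over the generic fiber extends as soon as it is regular at the generic points of the closed fiber. Hence
\[
H^0(\sC,H^{\otimes j})=\{s\in H^0(\sC_K,H^{\otimes j}) : |s|_v\leq1\text{ for all }v\}.
\]
As $H$ is ample, these modules determine the coarse curve. The sheaf $\pi_*M^{\otimes j}$ consists of the sections over the generic fiber that are regular at the generic points of the closed fiber. There the generators of $M$ are characterized by $\|\nabla/m\|_v=1$. So \eqref{eq:seifert} determines $(\sC,M)$. The markings and $\hbar$ are determined by density.
\end{proof}

\subsection{Admissible models}

From now on let $\xi_K$ be $\hbar$-stable, with $\sC_K$ smooth. Fix a rational section $m\neq0$ of $M$. Its divisor is a $\mathbb Q$-divisor on the coarse curve. Let $D$ and $\delta$ correspond to $m$, and let $a_i$ be as in Lemma~\ref{lem:norm}.

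By a \emph{model} we mean a family $X$ of pointed nodal curves over $R$ that extends the coarse curve of $\sC_K$. Put
\[
M_X=\overline{\operatorname{div}(m)}+\sum_B\alpha_BB,\qquad |t|^{\alpha_B}\|D\|_B=1,
\]
where $B$ runs over the components of the closed fiber. The surface $X$ has only singularities of type $A$. So near a closed point $p$ we have $M_X=\operatorname{div}(\varphi)$, where $\varphi$ is a fractional power of a rational function. We call $X$ \emph{admissible} if
\begin{equation}\label{eq:adm}
|\varphi|_v\|D\|_v\geq1
\end{equation}
for all $p$ and all vertices $v$ centered at $p$. For the components through $p$, equality holds by definition. Admissibility is preserved by base change.

\begin{lemm}\label{lem:admissible}
After a finite base change, an admissible model exists.
\end{lemm}

\begin{proof}
Let $\Pi$ be a finite set containing the markings, the support of $\operatorname{div}(m)$, and the zeros and poles of those of $\delta,a_1,\dots,a_n$ that are not zero. Choose a model with smooth components in which $\Pi$ extends to disjoint sections through smooth points. Near a closed point $p$, let $\theta$ generate the dual of $\omega_{X/R}(\Pi)$. Write $\delta=b_0\theta$ and $b_i=a_i^{1/i}$, and discard the $b_i$ that are zero. For $v$ centered at $p$ we have $|\theta|_v\geq1$, so
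\begin{equation}\label{eq:lower}
\|D\|_v\geq\max_i|b_i|_v .
\end{equation}
The divisors of $\varphi$ and the $b_i$ are supported on $\Pi$ and the closed fiber. So each of them is a unit times a monomial with rational exponents.

At a node $xy=t^e$, the monomial vertices lie along an edge parametrized by $\log|x|_v$. At a section $z=0$ of $\Pi$, they lie along a half-line parametrized by $\log|z|_v$. On these vertices and on the components, $|\theta|_v=1$, so \eqref{eq:lower} is an equality. Each $\log|b_i|_v$ is an affine function of the parameter. A toric blow-up and a base change insert a component at each of the finitely many places where the largest of these functions changes. We may thus assume that a single $b_i$ is largest along each edge and each half-line. We check \eqref{eq:adm} at the three kinds of points.

If $p$ is neither a node nor on $\Pi$, it lies on one component $B$. Then $|\varphi b_i|_v=|\varphi b_i|_B$ for all $i$, and \eqref{eq:lower} gives the claim.

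Let $p$ be a node, and let $b_i$ be largest along its edge. For all $v$ centered at $p$, the number $\log|\varphi b_i|_v$ is an affine function of $\log|x|_v$. This function vanishes at both ends of the edge, hence identically. Again \eqref{eq:lower} applies.

Let $p$ lie on the section $z=0$ through $q\in\Pi$, and let $b_i$ be largest along its half-line. Then $|\varphi b_i|_v=|z|_v^\beta$ for some $\beta\in\mathbb Q$, and it suffices to show that $\beta\leq0$. Let $v_s$ be the monomial vertex with $|z|=s$. Let $D_q$ and $\delta_q$ correspond to a generator of $M$ on a chart of $\sC_K$ at $q$, with coordinate $w$. For small $s$, the number $s^\beta=|\varphi|_{v_s}\|D\|_{v_s}$ is a constant multiple of $\|D_q\|_{v_s}$. We must show that the latter does not tend to zero with $s$.

By \eqref{eq:normdelta}, $|\delta_q|_{v_s}=|\delta_q(w)/w|_{v_s}$. If $q$ is not irregular, then $\delta_q(w)/w$ does not vanish at $q$, and we are done. If $q$ is irregular, then $|\delta_q|_{v_s}\to0$, and the leading term at $q$ is not nilpotent. Choose $c\in\overline K^\times$ and a local frame in which the leading term of $D_q/c$ is integral, with non-nilpotent reduction. For small $s$, the matrix of $D_q/c$ is congruent modulo $\fm_{v_s}$ to its value at $q$. Lemma~\ref{lem:norm} then gives $\|D_q\|_{v_s}=|c|$.
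\end{proof}

\subsection{Contracting tails and bridges}

\begin{lemm}\label{lem:contract}
There is an admissible model $X$ such that either the closed fiber is irreducible, or $M_X\cdot B>0$ for every component $B$ with $\deg\wl|_B\leq0$.
\end{lemm}

\begin{proof}
Start from any admissible model. Suppose that the closed fiber is reducible and has a component $B$ with $\deg\wl|_B\leq0$ and $M_X\cdot B\leq0$. Then $B$ is a smooth rational curve with one or two special points, so it can be contracted by a morphism of models $f:X\to X'$. We have $M_X=f^*M_{X'}+aB$ for some $a\in\mathbb Q$. Since $aB^2=M_X\cdot B\leq0$ and $B^2<0$, we get $a\geq0$.

Let $v$ be centered at $f(B)$. Let $\varphi'$ and $\varphi$ be local equations of $M_{X'}$ and $M_X$ at the centers of $v$. Then $\varphi/\varphi'$ has the effective divisor $aB$, so
\[
|\varphi'|_v\|D\|_v\geq|\varphi|_v\|D\|_v\geq1 .
\]
Thus $X'$ is admissible. The process stops because each step removes a component.
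\end{proof}

\subsection{Extending the connection}

\begin{prop}\label{prop:exist}
After a finite base change, $\xi_K$ extends to an $\hbar$-stable family.
\end{prop}

\begin{proof}
Take $X$ as in Lemma~\ref{lem:contract}. After a base change, the $\alpha_B$ are integers, and at each component $B$ there is an optimal lattice $\Lambda_B$ defined over $\sO_{X,B}$.

Define $(\sC,M)$ by \eqref{eq:seifert}, using the algebra $\bigoplus_j\sO_X(\lfloor jM_X\rfloor)$. Along a marking this is a root stack. At a node $xy=t^e$, let $a$ be the order of $M_X$ in the local class group $\mathbb Z/e$. There $\sC$ is the quotient of $\tilde x\tilde y=t^{e/a}$ by the balanced action of $\mu_a$. So $\sC$ is a family of twisted curves extending $\sC_K$. It is normal, and $m/\varphi$ is a local generator of $M$. At each $B$ we have $|\varphi\delta|_B\leq\|\varphi D\|_B=1$, so $\hbar$ extends to $\sC$.

Let $E$ be the sheaf of sections of $E_K$ that lie in $\Lambda_B$ for every $B$. It is coherent and flat over $R$. Its closed fiber embeds in $\bigoplus_B\Lambda_B/t\Lambda_B$, so it is torsion-free. As the $\Lambda_B$ are optimal, $\nabla$ extends to $E$. We have a prestable family.

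By admissibility and Proposition~\ref{prop:criterion}(2), this family satisfies S-1. So does every other prestable extension of $\xi_K$ on the same anchored curve. If the closed fiber is irreducible, S-2 follows from the generic fiber. Otherwise we use Lemma~\ref{lem:elementary}. A component with $\deg\wl>0$ has $\deg M\geq0$. Any other component has $\deg\wl\geq-1$ and $\deg M\geq1/N$. Hence S-2 holds.

We obtain S-3 by Langton's method \cite{La}. Write $\mu=\chi_M/r$, and put $E^0=E$. If $E^j/tE^j$ violates S-3, let $S^j$ be its largest submodule of maximal slope, let $Q^j$ be the quotient, and put $E^{j+1}=\ker(E^j\to Q^j)$. There is an exact sequence
\[
0\to Q^j\to E^{j+1}/tE^{j+1}\to S^j\to0,
\]
so $E^{j+1}$ is again prestable.

Suppose this never stops. Every nonzero submodule of $Q^j$ has slope less than $\mu(S^j)$. So either $\mu(S^{j+1})<\mu(S^j)$, or the slopes are equal and $S^{j+1}\to S^j$ is injective. The slopes have bounded denominators and exceed $\mu(E_K)$. After renumbering, all the maps $S^{j+1}\to S^j$ are therefore isomorphisms. Then multiplication by $t$ gives isomorphisms $E^j/E^{j+1}\cong E^{j+1}/E^{j+2}$. Hence the $E^0/E^j$ are compatible quotient modules, flat over $R/t^j$. They define an $R$-point of the projective scheme of quotient modules. Its generic fiber has slope $\mu(Q^0)<\mu(E_K)$, contradicting S-3 for $\xi_K$.
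\end{proof}

\subsection{The remaining rescaled limits}

Reducing $D/c$ on an optimal lattice at a vertex $v$ gives a differential equation or a Higgs field over $k(v)$. We call it a \emph{rescaled limit}. The components of the stable limit carry rescaled limits. All other vertices are centered at closed points, and for them we have the following.

\begin{theo}\label{thm:noloss}
Consider an $\hbar$-stable family over $R$ with smooth generic fiber, and a vertex $v$ centered at a closed point $p$ of a chart. Then $\Lambda=\sO_v\cdot E_p$ is optimal, and the rescaled limit $\overline D$ on $\Lambda/\fm_v\Lambda$ has constant coefficients. More precisely, $k(v)=k(u)$, the vector field of $\overline D$ is $(\alpha u+\beta)\partial_u$ with $\alpha,\beta\in k$, and $\Lambda/\fm_v\Lambda$ is spanned by a finite-dimensional $k$-subspace stable under $\overline D$.
\end{theo}

\begin{proof}
Take $c=1$ if $|\delta|_v\leq1$, and $|c|=|\delta|_v$ otherwise. Since $D$ preserves $E_p$, the operator $D/c$ preserves $\Lambda$, and $\|D\|_v\leq|c|$. Equality holds by Proposition~\ref{prop:criterion}(1). The image of $E_p$ in $\Lambda/\fm_v\Lambda$ is a quotient of $E|_p$. It spans, it is stable under $\overline D$ if $c=1$, and it is killed by $\overline D$ if $|c|>1$.

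The points specializing to $p$ form an open disc or annulus, with a coordinate $z$ for which $z\partial_z$ is logarithmic when $p$ is special. The vertex $v$ is the Gauss norm in a variable $u=(z-z_0)/\gamma$. If $p$ is special and $|z_0|\leq|\gamma|$, we may take $z_0=0$. Then $\delta u=hu$ with $h\in\sO_p$, and $h$ reduces to $h(p)$. In the other cases put $\rho=|z_0|$ if $p$ is special and $\rho=1$ if not, so that $|\gamma|<\rho$. The function $\delta(z)$ is bounded by $\rho$ on the disc $|z-z_0|<\rho$. So the coefficient of $u^j$ in $\delta u$ has absolute value at most $(|\gamma|/\rho)^{j-1}$, and the terms with $j\geq2$ vanish on reduction.
\end{proof}

\section{The moduli space}

\subsection{Boundedness}

\begin{lemm}\label{lem:bounded}
The stack $\sM$ is of finite type.
\end{lemm}

\begin{proof}
The degree of $H$ on each component is a positive integer, and the total degree is fixed. So the number of components is bounded. By Lemma~\ref{lem:elementary} and \cite{Ol}, the twisted curves form a bounded family. The degrees of $M$ on the components are then bounded too. Hence the anchored curves are bounded.

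For the modules we adapt Simpson's argument \cite{Si1}. For any coherent $F$,
\[
\chi_M(F\otimes M)-\chi_M(F)=N\sum_B\operatorname{rk}_B(F)\deg(M|_B).
\]
So tensoring with $M$ changes the slope $\mu=\chi_M/r$ by at most a uniform constant $c$. Let $E_1\subset\dots\subset E_l=E$ be the Harder--Narasimhan filtration of the underlying sheaf, with slopes $\mu_1>\dots>\mu_l$. Here $l\leq r(E)$. For $i<l$, condition S-3 shows that $E_i$ is not a submodule. The $\sO$-linear map $E_i\to(E/E_i)\otimes M$ is therefore nonzero, and $\mu_i\leq\mu_{i+1}+c$. Thus $\mu_l\geq\mu(E)-c\,r(E)$.

It follows that $\operatorname{Hom}(E,\sG\otimes\omega_\sC\otimes H^{\otimes(-j)})=0$ for all $j$ above a uniform bound. By Serre duality, $H^1(E\otimes\sG^\vee\otimes H^{\otimes j})=0$ for these $j$. So $\pi_*(E\otimes\sG^\vee)$ has bounded regularity with respect to a fixed very ample power of $H$. Hence $E$ is a quotient of $(\sG\otimes H^{\otimes(-j)})^{\oplus a}$, with $j$ and $a$ fixed, and it lies in a Quot scheme of finite type. The choices of $\nabla$ form a scheme of finite type over it.
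\end{proof}

\subsection{The valuative criteria}

We use the following theorem of Alper, Halpern-Leistner and Heinloth \cite[Theorem~A]{AHH}. An algebraic stack of finite type over $\CC$ with affine diagonal has a separated good moduli space if it is $\Theta$-reductive and S-complete. For a discrete valuation ring $R$ with uniformizer $t$ and fraction field $K$, put
\[
\Theta_R=[\mathbb A^1_R/\mathbb G_m],\qquad
\overline{\mathrm{ST}}_R=\big[\Spec\big(R[x,y]/(xy-t)\big)/\mathbb G_m\big],
\]
where $x$ and $y$ have opposite weights $\pm1$. The two conditions say that maps from $\Theta_R\setminus0$ and from $\overline{\mathrm{ST}}_R\setminus0$ extend across the closed point $0$.

\begin{lemm}\label{lem:graded}
Let $\xi$ be $\hbar$-stable, and let $E$ have a finite filtration by submodules with $\psi=0$. Then the associated graded module is $\hbar$-stable on the same anchored curve.
\end{lemm}

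\begin{proof}
The graded pieces are semistable of the same slope as $E$, and in particular torsion-free. So their sum satisfies S-3. By Lemmas~\ref{lem:split} and~\ref{lem:support}, the multiplicities of the eigenvalues of the leading terms are additive in exact sequences. So S-1 holds as well.
\end{proof}

\begin{lemm}\label{lem:theta}
The stack $\sM$ is $\Theta$-reductive.
\end{lemm}

\begin{proof}
A map $\Theta_K\to\sM$ is an equivariant family over $\mathbb A^1_K$. Over $\mathbb G_m$ it is the constant family with fiber $\xi_K$. By Proposition~\ref{prop:unique}, this trivialization of the anchored curve extends over $0$, and the extension is equivariant by density. By the Rees construction, the map is therefore a filtration $F_{i,K}$ of $E_K$ by submodules. The associated graded module satisfies S-3, so $\psi(F_{i,K})=0$ for all $i$.

A map from $\Theta_R\setminus0$ gives in addition an extension $E$ over $R$. Put $F_i=F_{i,K}\cap E$. The graded pieces are flat over $R$, so the closed fibers of the $F_i$ are submodules with $\psi=0$. By Lemma~\ref{lem:graded}, their Rees module is an $\hbar$-stable family over $\Theta_R$.
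\end{proof}

\begin{lemm}\label{lem:scomplete}
The stack $\sM$ is S-complete. Two families over $R$ with isomorphic generic fibers have S-equivalent geometric closed fibers.
\end{lemm}

\begin{proof}
A map from $\overline{\mathrm{ST}}_R\setminus0$ is a pair of families over $R$ with an isomorphism over $K$. By Proposition~\ref{prop:unique}, they have the same anchored curve. So they are two lattices $E,E'\subset E_K$. Put $L_i=E\cap t^iE'$ and $L=\bigoplus_iL_i$. Let $x$ act by the inclusions $L_i\subset L_{i-1}$, and let $y$ act by $t:L_i\to L_{i+1}$. Then $L$ is coherent, because $L_i=E$ for $i\ll0$ and $L_i=t^iE'$ for $i\gg0$. It carries $\nabla$ and restricts to the given families.

The element $x$ is injective on $L$, and $y$ is injective on $L/xL=\bigoplus L_i/L_{i+1}$. So $L$ is flat at the origin. Its fiber there is $\bigoplus G_i$, where
\[
G_i=L_i/(L_{i+1}+tL_{i-1}).
\]
This is the graded module of the decreasing filtration $F_i=L_i/tL_{i-1}$ of $E/tE$. It is also the graded module of the increasing filtration $F'_i=L_i/L_{i+1}$ of $E'/tE'$. Hence $\psi(F_i)+\psi(F'_{i-1})=0$. By S-3 neither term is positive, so both vanish. Lemma~\ref{lem:graded} shows that $L$ is an $\hbar$-stable family, and both closed fibers are S-equivalent to $\bigoplus G_i$.
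\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Combine Propositions~\ref{prop:exist} and~\ref{prop:unique} with Lemma~\ref{lem:scomplete}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moduli}]
By Lemmas~\ref{lem:open}, \ref{lem:isom} and~\ref{lem:bounded}, the stack $\sM$ is algebraic and of finite type, with affine diagonal. By Lemmas~\ref{lem:theta} and~\ref{lem:scomplete}, it has a separated good moduli space $\mathbf M$.

Two objects have the same image in $\mathbf M$ exactly when they specialize to the same closed point of $\sM$. Such a specialization is realized by a map from $\Theta_\CC$, by the Hilbert--Mumford criterion for good moduli spaces \cite{AHH}. We have identified these maps with the filtrations by submodules with $\psi=0$. So the closed point to which an object specializes is the sum of its Jordan--H\"older factors, and the closed points of $\mathbf M$ are the S-equivalence classes.

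In particular, the open substack of smooth curves is a union of fibers of $\sM\to\mathbf M$. So its image $\mathbf M^{\mathrm{sm}}$ is open. The closure of $\mathbf M^{\mathrm{sm}}$ is separated and of finite type. By Chow's lemma, it is proper if every $\CC(\!(t)\!)$-point of $\mathbf M^{\mathrm{sm}}$ extends over $\CC[\![t]\!]$ after a finite base change. After such a base change the point lifts to $\sM$, and Theorem~\ref{thm:reduction} extends it.
\end{proof}

\end{document}
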